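\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[all,cmtip]{xy}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\z}{\mathbb Z_2}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bH}{\mathbb H}
\newcommand{\bL}{\mathbb L}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\m}{\mathfrak m}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title{Universal quadratic refinements and homotopy types of $4$-manifolds}
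\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify $4$-dimensional Poincar\'e complexes, orientable or not, whose fundamental group has cohomological dimension at most two. The invariants are the group, the first two Wu classes and the equivariant intersection form. This solves a problem of Hillman. The method is to treat the fundamental class as a quadratic refinement of the cup product, with values in a universal group.

We then show that the bound on the dimension is sharp. For a group of dimension three, we construct closed spin topological $4$-manifolds that have the same quadratic $2$-type but are not homotopy equivalent.
\end{abstract}

\maketitle

\section{Introduction}
By work of Whitehead and Milnor, a closed simply connected $4$-manifold is determined up to homotopy by its intersection form. For a general fundamental group $\pi$, Hambleton and Kreck \cite{HK} introduced the \emph{quadratic $2$-type}, which consists of $\pi$, the module $\pi_2$, the $k$-invariant in $H^3(\pi;\pi_2)$ and the equivariant intersection form. Whether these data determine the homotopy type is a basic question, see for example \cite{Ha}. Recent positive results concern $3$-manifold groups \cite{HKPR} and the groups $\Z/p\rtimes\Z$ \cite{Pa}. The usual proofs recover the fundamental class from a bilinear form, and so they need control of the torsion in the coinvariants of Whitehead's group $\Gamma(\pi_2)$.

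Conant, Schneiderman and Teichner \cite{CST} met a similar $2$-torsion problem when comparing twisted and framed Whitney towers. They identified the twisted intersection invariant as the \emph{universal quadratic refinement} of the framed one. An element of the universal group is then framed exactly when its ``twisting'' vanishes, and the twisting is a linear invariant modulo $2$. In this paper we apply their idea to the fundamental class of a $4$-manifold. The twisting turns out to be the Wu class, and in dimension two the framed part can be changed as needed without knowing its torsion.

\subsection{Groups of dimension two}
Fix a finitely presented group $\pi$ and a character $w\colon\pi\to\{\pm1\}$, and give $\Lambda:=\Z\pi$ the involution $\bar g=w(g)g^{-1}$. A \emph{Poincar\'e complex over $(\pi,w)$} is a connected, finitely dominated, $4$-dimensional Poincar\'e complex $X$ with an identification $(\pi_1X,w_1X)=(\pi,w)$ and a fundamental class $[X]\in H_4(X;\Z^w)$. An \emph{equivalence} is a homotopy equivalence preserving these data. We write $c\colon X\to B\pi$ for the classifying map.

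The intersection form $\lambda_X$ on $\pi_2X$ induces the \emph{reduced form} on $\pi_2X/\Rad$, where $\Rad$ is the radical of $\lambda_X$. A form is \emph{even} if the coefficient of $1\in\pi$ in $\lambda(x,x)$ is even for all $x$, and \emph{odd} otherwise. If $\lambda_X$ is even, then the Wu class $v_2(X)=w_2+w_1^2$ equals $c^*v_X$ for a unique $v_X\in H^2(\pi;\z)$.

\begin{thm}\label{thm:two}
Let $\pi$ be finitely presented of cohomological dimension at most two.
\begin{enumerate}
\item Two Poincar\'e complexes $X,X'$ over $(\pi,w)$ are equivalent if and only if their reduced forms are isometric and, in the even case, $v_X=v_{X'}$. Every isometry of the reduced forms is then induced by an equivalence.
\item The reduced forms that occur are exactly the nonsingular hermitian forms on finitely generated projective $\Lambda$-modules. Each even form occurs with each class in $H^2(\pi;\z)$.
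\end{enumerate}
\end{thm}

In particular, the complexes with $\lambda_X=0$ correspond bijectively to the elements of $H^2(\pi;\z)$.

Part (i) is the goal of a series of papers by Hillman, collected in \cite{Hi}. He reached it for some classes of groups, such as free groups and surface groups, and for one-ended groups under a hypothesis on the $2$-torsion in $\Z^w\otimes_\Lambda\Gamma(H^2(\pi;\Lambda))$. The structure of $\pi_2X$ (Proposition~\ref{prop:split}), the constructions behind part (ii), and the idea of varying the Postnikov map by $H^2(\pi;\pi_2X)$ are all in \cite{Hi}. What is new is that the effect of this variation is computed in the universal quadratic group, which removes every additional hypothesis.

Hambleton, Kreck and Teichner \cite{HKT} classified \emph{oriented manifolds} up to $s$-cobordism when $B\pi$ is a finite $2$-complex and $\pi$ satisfies assembly conditions. Theorem~\ref{thm:two} needs no such conditions. If they are imposed, surgery extends the classification of \cite{HKT} to non-orientable manifolds.

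\begin{cor}\label{cor:top}
Let $\pi$ be as in Theorem~\ref{thm:two}. Assume that $\operatorname{Wh}(\pi)=0$ and that the assembly map $H_n(\pi;\bL\langle1\rangle^w)\to L_n(\Lambda)$ is injective for $n=4$ and surjective for $n=5$. Then two closed topological $4$-manifolds over $(\pi,w)$ are $s$-cobordant if they have the same invariants in Theorem~\ref{thm:two} and the same Kirby--Siebenmann invariant.
\end{cor}

The assumptions follow from the Farrell--Jones conjecture. For the solvable Baumslag--Solitar groups, including $\Z^2$ and the Klein bottle group, they hold by \cite{We}, and the manifolds are then homeomorphic by \cite{FQ}.

\subsection{Groups of dimension three}
For groups of dimension four the quadratic $2$-type fails for a simple reason, namely that it does not record $c_*[X]\in H_4(\pi;\Z^w)$. For instance, if $M$ is aspherical with nonzero signature, then $M\#M$ and $M\#{-M}$ have the same group and trivial $\pi_2$. In dimension three the class $c_*[X]$ vanishes, and there are positive results for $3$-manifold groups \cite{HKPR} and, after stabilization, for right-angled Artin groups \cite{HH}. Nevertheless, the analogue of Theorem~\ref{thm:two} is false.

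\begin{thm}\label{thm:three}
There are a group $\pi$ with a finite $3$-dimensional classifying space and closed spin topological $4$-manifolds $M,M'$ with fundamental group $\pi$ such that
\begin{enumerate}
\item $M$ and $M'$ have isomorphic quadratic $2$-types,
\item $M\#(S^2\times S^2)$ and $M'\#(S^2\times S^2)$ are homeomorphic, and
\item $M$ and $M'$ are not homotopy equivalent.
\end{enumerate}
\end{thm}

\subsection{The organizing diagram}
For $\pi$ of dimension at most two and $A=\pi_2X$, the proof of Theorem~\ref{thm:two} takes place in the following diagram, whose terms are defined in Section~\ref{sec:defs}.
\[
\xymatrix{
A\otimes_\pi A\ar[r]^{p}&\Gamma_\pi(A)\ar@{>->}[d]\ar@{->>}[r]&\z\otimes_\Lambda A\\
H^2(X;A)\ar[r]^{\mu}&F(A)\ar@{->>}[d]^{\ell}\ar[r]^{h}\ar[ur]_{\tw}&A\otimes_\pi A\\
&\Hom_\Lambda(D,A)&
}
\]
The top row and the column are exact. The homotopy type of $X$ is determined by a value of the quadratic function $\mu$, while the cup product only gives $h\circ\mu$. We never need $h$ to be injective on all of $\Gamma_\pi(A)$. For Theorem~\ref{thm:three} we turn to the part of the universal group that the intersection form does not see. It gives an invariant of Arf type, defined in Section~\ref{sec:arf}.

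\section{The basic definitions}\label{sec:defs}
Modules are left $\Lambda$-modules, and right modules are converted by the involution. We put
\[
A\otimes_\pi A':=\Z^w\otimes_\Lambda(A\otimes A')\quad\text{and}\quad\bar A:=\z\otimes_\Lambda A,
\]
using the diagonal action. Thus classes $u\in H^2(X;A)$ and $u'\in H^2(X;A')$ have a product $\langle u\cup u',[X]\rangle\in A\otimes_\pi A'$. We identify $A\otimes_\pi\Lambda$ with $A$.

\begin{defn}[{\cite[Section 7]{CST}}]
Let $M_e\xrightarrow{h}M_{ee}\xrightarrow{p}M_e$ be homomorphisms of abelian groups with $hph=2h$. A \emph{quadratic refinement} of a bilinear map $\lambda\colon A\times A\to M_{ee}$ is a function $\mu\colon A\to M_e$ with
\[
\mu(a+b)=\mu(a)+\mu(b)+p\lambda(a,b)\quad\text{and}\quad h\mu(a)=\lambda(a,a).
\]
It is \emph{commutative} if $ph=2$.
\end{defn}

Every hermitian form has a universal commutative refinement \cite{CST}. For the form $A\times A\to A\otimes A$, its target is generated by symbols $\gamma(a)$ and symmetric bilinear symbols $[a,b]=p(a\otimes b)$, with the relations
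\[
\gamma(a+b)=\gamma(a)+\gamma(b)+[a,b],\qquad 2\gamma(a)=[a,a].
\]
This is Whitehead's group $\Gamma(A)=H_4(K(A,2))$ \cite{Wh}, where $\gamma(a)$ is the class of the map $\CP^2\to K(A,2)$ given by $a$. Put $\Gamma_\pi(A):=\Z^w\otimes_\Lambda\Gamma(A)$. The presentation gives an exact sequence
\begin{equation}\label{eq:twist}
A\otimes_\pi A\overset{p}{\longrightarrow}\Gamma_\pi(A)\longrightarrow\bar A\longrightarrow0,
\end{equation}
in which $\gamma(a)$ maps to the class of $a$. It is the counterpart of the sequence in \cite{CST} that compares framed and twisted trees.

\emph{From here to the end of Section~\ref{sec:classification}, the group $\pi$ is finitely presented of cohomological dimension at most two.} Then $\Z$ has a resolution $0\to R_2\to R_1\to R_0$ by finitely generated projective modules. We set $D:=H^2(\pi;\Lambda)$, the cokernel of the dual map $R^1\to R^2$.

\begin{defn}
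For a finitely generated module $A$, let $B(A):=E\pi\times_\pi K(A,2)$, and let $\iota\in H^2(B(A);A)$ be its fundamental class. Classes $u\in H^2(X;A)$ correspond to maps $u\colon X\to B(A)$ over $B\pi$. Put
\[
F(A):=H_4(B(A);\Z^w)\quad\text{and}\quad\mu(u):=u_*[X]\in F(A).
\]
We define three homomorphisms on $F(A)$.
\begin{enumerate}
\item $h(t):=\langle\iota\cup\iota,t\rangle\in A\otimes_\pi A$.
\item $\ell(t)\in\Hom_\Lambda(D,A)$ sends $\delta$ to $\langle\iota\cup\delta,t\rangle$.
\item The \emph{twisting} $\tw(t)\in\bar A$ is given by $a(\tw(t))=\langle(a\iota)^2,t\rangle$ for all $a\in\Hom_\Lambda(A,\z)$. This makes sense because squaring is additive modulo $2$.
\end{enumerate}
\end{defn}

We shall use the following theorem, proved in \cite{HK} for finite groups and by Baues and Bleile in general.

\begin{thm}[\cite{BB}]\label{thm:BB}
Let $B$ be a connected space with $\pi_iB=0$ for $i>2$. Let $u\colon X\to B$ and $u'\colon X'\to B$ be maps from $4$-dimensional Poincar\'e complexes which are isomorphisms on $\pi_1$ and $\pi_2$ and identify the orientation characters. If $u_*[X]=u'_*[X']$, then there is a homotopy equivalence $f\colon X\to X'$ of degree one with $u'f\simeq u$.
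\end{thm}

\section{The main exact sequences}
\begin{lem}\label{lem:F}
The functor $F$ has the following properties.
\begin{enumerate}
\item The sequence $0\to\Gamma_\pi(A)\to F(A)\xrightarrow{\ell}\Hom_\Lambda(D,A)\to0$ is exact.
\item If $\ell(t)=0$ and $\tw(t)=0$, then $t\in p(A\otimes_\pi A)$.
\item $F(A\oplus A')=F(A)\oplus F(A')\oplus(A\otimes_\pi A')$. The last summand is included by $a\otimes a'\mapsto[a,a']$, and the projection onto it is $\langle\iota\cup\iota',-\rangle$.
\item If $P$ is projective, then $h$ is injective on $F(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
\noindent{\bf Proof of (i)}: In degrees $0$ to $4$, the homology of $K(A,2)$ is $\Z,0,A,0,\Gamma(A)$. Since $\pi$ has dimension at most two, the Serre spectral sequence gives an exact sequence
\[
0\to\Gamma_\pi(A)\to F(A)\to H_2(\pi;A\otimes\Z^w)\to0.
\]
The last map caps with $\iota$ and projects to $B\pi$. Its target is
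\[
\Ker(R_2\otimes_\pi A\to R_1\otimes_\pi A)=\Hom_\Lambda(D,A),
\]
where the identification is by evaluation of cohomology classes. So the last map is $\ell$.

\noindent{\bf Proof of (ii)}: The twisting of $\gamma(a)$ is the class of $a$. Now apply (i) and \eqref{eq:twist}.

\noindent{\bf Proof of (iii)}: We have $F(0)=0$, so the map $F(A\oplus A')\to F(A)\oplus F(A')$ is split by the inclusions. By (i), its kernel is the same as for $\Gamma_\pi$, namely $A\otimes_\pi A'$. The class $\iota\cup\iota'$ vanishes on the first two summands. It takes the value $a\otimes a'$ on $\gamma(a+a')$, and hence also on $[a,a']$.

\noindent{\bf Proof of (iv)}: By passing to a retract, we may assume that $P$ is free. Since $\Hom_\Lambda(D,\Lambda)=\Ker(R_2\to R_1)=0$, we have $F(P)=\Gamma_\pi(P)$. Choose a $\Z$-basis of $P$ that is freely permuted by $\pi$. Then $\Gamma(P)$ has a basis of elements $\gamma(b)$ and $[b,b']$ with $b\neq b'$, and these map to $b\otimes b$ and $b\otimes b'+b'\otimes b$. No element of the torsion-free group $\pi$ interchanges $b$ and $b'$. So $\Gamma(P)\to P\otimes P$ is a split injection of modules.
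\end{proof}

\begin{prop}\label{prop:quadratic}
The function $\mu\colon H^2(X;A)\to F(A)$ is a quadratic refinement of the cup product. That is, $h\mu(u)=\langle u\cup u,[X]\rangle$ and
\[
\mu(u+u')=\mu(u)+\mu(u')+p\langle u\cup u',[X]\rangle.
\]
Moreover, $\mu$ vanishes on $c^*H^2(\pi;A)$.
\end{prop}

\begin{proof}
The first formula holds by definition. By Lemma~\ref{lem:F}(iii), the element $\mu(u,u')\in F(A\oplus A)$ has components $\mu(u)$, $\mu(u')$ and $\langle u\cup u',[X]\rangle$. Applying the addition map $A\oplus A\to A$ gives the second formula. If $u=c^*\phi$, then the map $u$ factors through $B\pi$, and $H_4(\pi;\Z^w)=0$.
\end{proof}

The next result is known \cite{Hi,HKT}. We include a proof that covers all the groups in question.

\begin{prop}\label{prop:split}
The map $\delta\mapsto c^*\delta\cap[X]$ identifies $D$ with $\Rad\subset\pi_2X$. The quotient $\pi_2X/D$ is finitely generated and projective, and the reduced form is nonsingular.
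\end{prop}

\begin{proof}
Let $C$ be the chain complex of the universal cover of $X$. Since $R$ has length two and $H_1(C)=0$, the map $c_*\colon C\to R$ has a homotopy section. Thus $C\simeq R\oplus C'$, where the homology of $C'$ lies in degrees $\geq2$.

The dual map $R^{4-*}\to C^{4-*}\simeq C$ is split injective with complement $(C')^{4-*}$. Homotopy classes of maps $R^{4-*}\to R$ form the group $H_4(R\otimes_\pi R)=H_4(\pi;\Z^w)=0$. Hence
\[
C'\simeq R^{4-*}\oplus C''\quad\text{and}\quad R\oplus C''\simeq(C')^{4-*}
\]
for a finite projective complex $C''$. Both $C''$ and $(C'')^{4-*}$ are summands of $C'$, so both have homology only in degrees $\geq2$. It follows that $C''$ is equivalent to a finitely generated projective module $P$ placed in degree $2$. Therefore $\pi_2X=D\oplus P$.

Since $H^3(\pi;\Lambda)=0$, duality and universal coefficients give the exact sequence
\[
0\to D\to\pi_2X\xrightarrow{\lambda_X}\Hom_\Lambda(\pi_2X,\Lambda)\to0.
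\]
Its last term is $\Hom_\Lambda(P,\Lambda)$, because $\Hom_\Lambda(D,\Lambda)=0$.
\end{proof}

\section{The classification in dimension two}\label{sec:classification}
\begin{proof}[Proof of Theorem~\ref{thm:two}]
\noindent{\bf Proof of (i)}: The conditions are clearly necessary. Assume that they hold. Use the given isometry to identify both reduced modules with one module $P$, and put $A:=D\oplus P$.

Since $H^3(\pi;A)=0$, evaluation on spheres $H^2(X;A)\to\Hom_\Lambda(\pi_2X,A)$ is onto. By Proposition~\ref{prop:split}, we can choose $u=(u_D,u_P)\in H^2(X;A)$ so that $u_D$ evaluates to a retraction $\pi_2X\to D$ and $u_P$ evaluates to the projection $\pi_2X\to P$. Choose $u'\in H^2(X';A)$ in the same way. Both maps to $B(A)$ are isomorphisms on $\pi_1$ and $\pi_2$. By Theorem~\ref{thm:BB}, it suffices to adjust these choices until $\mu(u)=\mu(u')$.

\emph{Step 1: We have $\mu(u_P)=\mu(u'_P)$.} By Lemma~\ref{lem:F}(iv), it is enough to compare the images in $P\otimes_\pi P$. Since $P$ is projective, $h\mu(u_P)$ is determined by the products $\langle au_P\cup bu_P,[X]\rangle$ for $a,b\in\Hom_\Lambda(P,\Lambda)$. Such a product is the intersection number of the Poincar\'e duals of $au_P$ and $bu_P$. Modulo $D$, these duals are the elements of $P$ that correspond to $a$ and $b$ under the reduced form. So the products are the same for $X$ and $X'$.

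\emph{Step 2: We have $\ell\mu(u_D)=\ell\mu(u'_D)=\id_D$.} Indeed, for $\delta\in D$,
\begin{equation}\label{eq:delta}
\langle u\cup c^*\delta,[X]\rangle=u(c^*\delta\cap[X])=\delta\in A,
\end{equation}
and likewise for $u'$.

\emph{Step 3: We may assume that $\tw\mu(u_D)=\tw\mu(u'_D)$.} For $a\colon D\to\z$, the Wu formula reads
\begin{equation}\label{eq:wu}
a(\tw\mu(u_D))=\langle au_D\cup v_2(X),[X]\rangle.
\end{equation}
In the even case, lift $v_X=v_{X'}$ to some $\delta\in D$. This is possible because $H^2(\pi;-)$ is right exact. By \eqref{eq:delta} and \eqref{eq:wu}, both twistings equal the class of $\delta$ in $\bar D$.

In the odd case, choose a sphere $x$ with odd self-intersection, and let $a\colon P\to\z$ be intersection with $x$ modulo $2$. Then $au_P$ differs from the dual of $x$ by a class from $H^2(\pi;\z)$, and the square of such a class is zero. So $(au_P)^2\neq0$, and hence $\tw\mu(u_P)\neq0$ in $\bar P$. We are free to replace $u_D$ by $u_D+\beta u_P$ for any $\beta\colon P\to D$. By the Wu formula, this adds $\bar\beta(\tw\mu(u_P))$ to $\tw\mu(u_D)$. Every linear map $\bar P\to\bar D$ is induced by some $\beta$, because $P$ is projective. So we can make $\tw\mu(u_D)$ zero, and we do the same for $X'$.

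\emph{Step 4: The remaining difference can be removed.} By Steps 2 and 3 and Lemma~\ref{lem:F}(ii), the difference $\mu(u'_D)-\mu(u_D)$ lies in $p(D\otimes_\pi D)$. Together with Step~1 and Lemma~\ref{lem:F}(iii), this gives
\[
\mu(u')-\mu(u)=p\Big(\sum_i\delta_i\otimes a_i\Big)\qquad\text{with }\delta_i\in D,\ a_i\in A.
\]
Regard $a_i$ as a homomorphism $\Lambda\to A$, and put $\phi:=\sum_i(a_i)_*\delta_i\in H^2(\pi;A)$. By \eqref{eq:delta}, we have $\langle u\cup c^*\phi,[X]\rangle=\sum_i\delta_i\otimes a_i$. Proposition~\ref{prop:quadratic} now yields
\[
\mu(u+c^*\phi)=\mu(u)+p\Big(\sum_i\delta_i\otimes a_i\Big)=\mu(u').
\]
The class $u+c^*\phi$ agrees with $u$ on spheres. So Theorem~\ref{thm:BB} provides an equivalence that induces the given isometry.

\noindent{\bf Proof of (ii)}: Necessity is Proposition~\ref{prop:split}. For existence we use two constructions of Hillman \cite{Hi}. Let $Z$ be a Poincar\'e complex over $(\pi,w)$.
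\begin{itemize}
\item A finitely generated projective summand of $\pi_2Z$ on which $\lambda_Z$ is nonsingular is the kernel of a $2$-connected degree one map from $Z$ to a Poincar\'e complex.
\item A nonsingular hermitian form on a finitely generated projective module is the kernel form of a $2$-connected degree one map from a Poincar\'e complex to $Z$.
\end{itemize}
If the kernel form is even, such a map preserves $v_2$, because it splits the mod $2$ intersection form orthogonally.

Given $v\in H^2(\pi;\z)$, take a $5$-dimensional thickening of a finite presentation complex of $\pi$ with $w_1=w$ and $w_2=v+w^2$. Its boundary has an even form and Wu class $c^*v$. Remove its reduced form by the first construction, and add the desired form by the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:top}]
By Theorem~\ref{thm:two} there is a homotopy equivalence $f\colon M'\to M$, and it is simple. The surgery obstruction on $[M,G/TOP]=H_4(M;\bL\langle1\rangle^w)$ factors through the assembly map, which is injective. So its kernel $\mathcal K$ is the kernel of $c_*$. By the Atiyah--Hirzebruch spectral sequence,
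\[
\mathcal K\cong\Ker\big(H_2(M;\z)\to H_2(\pi;\z)\big),
\]
the group of spherical classes. Let $x\in\mathcal K$ be the normal invariant of $f$.

Every spherical class on which $w_2$ vanishes is the normal invariant of a self-equivalence of $M$, namely a pinch map \cite{CH,KT}. The change in the Kirby--Siebenmann invariant is a homomorphism $\mathcal K\to\z$, and it therefore vanishes on $\Ker w_2$. For $M\#\CP^2$ this homomorphism is nonzero, as the equivalence $M\#{*\CP^2}\to M\#\CP^2$ shows, so there it equals $w_2$. Applying this to $f\#\id$ gives $w_2(x)=\ks(M')-\ks(M)=0$. Hence $f$ is normally bordant to a self-equivalence of $M$.

The obstruction to turning this bordism into an $s$-cobordism lies in $L_5(\Lambda)$. The composite
\[
H_5(M;\bL\langle1\rangle^w)\to H_5(\pi;\bL\langle1\rangle^w)=H_1(\pi;\Z^w)\to L_5(\Lambda)
\]
is onto. So we can change the normal bordism until the obstruction vanishes, and $5$-dimensional surgery completes the proof.
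\end{proof}

\section{An invariant of Arf type}\label{sec:arf}
In this section $X$ is a closed oriented $4$-manifold whose group $\pi$ has $H^4(\pi;\z)=0$. We write $x\cdot y\in\Z$ for the ordinary intersection number in $X$.

Let $\epsilon\colon\Lambda\to\Z$ be the augmentation, and let $\m:=\epsilon^{-1}(2\Z)$. Extend each $\chi\in H^1(\pi;\Z)$ additively to $\Lambda$, so that $\chi(gr)=\chi(r)+\chi(g)\epsilon(r)$ for $g\in\pi$. Then there are module homomorphisms
\[
a,\,b_\chi\colon\m\to\z,\qquad a(r):=\epsilon(r)/2,\qquad b_\chi(r):=\chi(r).
\]

\begin{defn}
Let $x\in\pi_2X$ map to zero in $H_2(X;\z)$. Its Poincar\'e dual in $H^2(X;\Lambda)$ lifts to some $u\in H^2(X;\m)$. Define $q(x)\in\Hom(H^1(\pi;\Z),\z)$ by
\[
q(x)(\chi):=\langle au\cup b_\chi u,[X]\rangle.
\]
\end{defn}

\begin{rem}
The quadratic function $r\mapsto a(r)b_\chi(r)$ gives a homomorphism $\Gamma_\pi(\m)\to\z$. It takes the value $\chi(g)$ on $[g+1,g-1]$, although $h$ sends this element to zero in $\Lambda\otimes_\pi\Lambda$. This is why $q$ can see more than the intersection form.
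\end{rem}

\begin{lem}\label{lem:q}
The element $q(x)$ is independent of $u$. For $y\in\pi_2X$ and $g\in\pi$,
\begin{align}
q(x+2y)(\chi)&=q(x)(\chi)+\chi(\lambda_X(y,x)),\label{eq:q1}\\
q(x+(g-1)y)(\chi)&=q(x)(\chi)+\chi(g)\,(x\cdot y)/2.\label{eq:q2}
\end{align}
\end{lem}

\begin{proof}
The map $(a,b_\chi)$ lifts to the module $\z\oplus\Z_4$ on which $g$ acts by $(s,t)\mapsto(s,t+2\chi(g)s)$. As an extension of $\z\oplus\z$ by $\z$, this module has connecting homomorphism $(s,t)\mapsto\chi\cup s+Sq^1t$. Hence
\[
Sq^1(b_\chi u)=\chi\cup au.
\]
Two choices of $u$ differ by the coboundary of some $z\in H^1(X;\z)=H^1(\pi;\z)$. This changes $au$ by $Sq^1z$ and $b_\chi u$ by $\chi\cup z$. So the product changes by
\[
Sq^1z\cup b_\chi u+au\cup\chi\cup z+Sq^1z\cup\chi\cup z=Sq^1(z\cup b_\chi u)+\chi\cup z^3.
\]
The first term on the right vanishes because $X$ is oriented. The second vanishes because $H^4(\pi;\z)=0$.

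Let $\hat y\in H^2(X;\z)$ be dual to $y$. For $r\in\m$, we lift the dual of $ry$ by applying the homomorphism $\Lambda\to\m$, $s\mapsto s\bar r$, to the dual of $y$. With this lift, adding $2y$ to $x$ adds $\hat y$ to $au$ and fixes $b_\chi u$. Adding $(g-1)y$ fixes $au$ and adds $\chi(g)\hat y$ to $b_\chi u$. The two formulas follow, since $u$ takes the value $\lambda_X(y,x)$ on $y$.
\end{proof}

By construction, $q$ is natural under homotopy equivalences, and $q(x)$ does not change when $X$ is replaced by $X\#(S^2\times S^2)$.

\section{Proof of Theorem~\ref{thm:three}}
We use groups of the kind introduced by Bestvina and Mess \cite{BM}. Over their classifying spaces we carry out the Kummer construction, regarded as a singular circle fibration as in \cite{Fo}. In this section, a \emph{lattice} carries an integer-valued form. On $\pi_2$ this form is the intersection form of the universal cover. The \emph{even sublattice} consists of the vectors of even square.

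\subsection{The group}
Let $\Delta$ be a flag triangulation of $\RP^2$ with vertex set $\{1,\dots,d\}$. Let $Q\subset[-1,1]^d$ be the union of the faces whose set of free coordinates is empty or spans a simplex of $\Delta$. This cube complex has $2^d$ vertices, each with link $\Delta$, and it is a $3$-manifold away from them. It is nonpositively curved, and hence aspherical \cite{Da}. Put $\pi:=\pi_1Q$.

Two non-adjacent vertices of $\Delta$ give a retraction of $Q$ onto the boundary of a square, so $H^1(\pi;\Z)\neq0$. The complement of the vertices in the universal cover $\widetilde Q$ is a connected non-orientable manifold, so $H^3(\pi;\Lambda)=H^3_c(\widetilde Q)=\z$. Since $H^3(\pi;-)$ is right exact, evaluation on the generator of $H_3(Q;\z)=\z$ is an isomorphism
\begin{equation}\label{eq:H3}
H^3(\pi;A)\cong\bar A
\end{equation}
for every module $A$. We regard $k$-invariants as elements of $\bar A$. For a space $X$ with group $\pi$ and $\pi_2X=A$, there is an exact sequence $H_3(\pi;\z)\to\bar A\to H_2(X;\z)$ whose first map is evaluation of $k$. So $k$ generates the kernel of $\bar A\to H_2(X;\z)$.

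\subsection{The Kummer manifold}
Remove open cone neighborhoods of the vertices of $Q$, and call the result $Q^\circ$. Cap off the orientation cover of $Q^\circ$ with balls. This gives a closed oriented $3$-manifold $Y$ with an orientation-reversing involution $\sigma$ such that $Y/\sigma=Q$.

The involution $(y,z)\mapsto(\sigma y,\bar z)$ of $Y\times S^1$ preserves orientation and has isolated fixed points. In the quotient, replace each cone on $\RP^3$ by the disk bundle over $S^2$ with Euler number $-2$. We obtain a closed oriented manifold $X$ with a map $X\to Q$, which is a circle bundle over $Q^\circ$.

Over the cone neighborhood of a vertex $j$ lies the boundary connected sum $V_j$ of two disk bundles. Their zero sections $E_j^\pm$ correspond to $z=\pm1$. The circle fiber is the product of the two generators of $\pi_1\partial V_j=\z*\z$. Each $V_j$ is simply connected, so $\pi_1X=\pi$. Put $A:=\pi_2X$.

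Now let $j$ run over the vertices of $\widetilde Q$, and orient the spheres $E_j^\pm\subset\widetilde X$ equivariantly. Let $I$ be the lattice with orthogonal basis $\{e_j,e_j'\}$, each vector having square $-1$. It is a free $\Lambda$-module of rank $n:=2^{d+1}$.

\begin{lem}\label{lem:kummer}
The manifold $X$ has the following properties.
\begin{enumerate}
\item Sending $E_j^\pm$ to $e_j\pm e'_j$ identifies $A/\Rad$ with the even sublattice of $I$.
\item The $k$-invariant is the class of $\sum_jE_j^+$, summed over one lift of each vertex of $Q$.
\item $X$ is spin.
\end{enumerate}
\end{lem}

\begin{proof}
\noindent{\bf Proof of (i)}: Let $Y'$ be the pullback of $Y$ to $\widetilde Q$. In $H_2(\widetilde X;\Q)$, the orthogonal complement of the $E_j^\pm$ is the invariant part of $H_2(Y'\times S^1;\Q)$. The invariant part of $H_2(Y';\Q)$ is $H_2(\widetilde Q;\Q)=0$. So the complement is spanned by products of loops with $S^1$, and the form vanishes on these. Therefore orthogonal projection embeds $A/\Rad$ isometrically in $I\otimes\Q$.

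Given an arc $\alpha$ between two vertices of $\widetilde Q$, cap off the cylinder over $\alpha$ in the pieces $V_j$ at its ends. This gives a class $C_\alpha\in A$. The fiber represents $(1,1)\in H_1(\partial V_j)=\z\oplus\z$, so each cap has odd intersection number with both $E_j^+$ and $E_j^-$. Thus $C_\alpha$ projects to a vector of $I$ that is supported at the two ends of $\alpha$ and has odd coordinate sum at each end.

Let $G\subset\widetilde X$ be the preimage of the $1$-skeleton $\widetilde Q^{(1)}$. The fibers are connected, so $H_2(\widetilde X,G)\cong H_2(\widetilde Q,\widetilde Q^{(1)})$. Since $H_2(\widetilde Q)=0$, the map $H_2(G)\to A$ is onto. By Mayer--Vietoris, $A$ is then generated by the $E_j^\pm$ and the $C_\alpha$ for edges $\alpha$. Their images generate the even sublattice, because $\widetilde Q^{(1)}$ is connected.

\noindent{\bf Proof of (ii)}: The section $z=1$ over $Q^\circ$ is a $3$-manifold in $X$. Its boundary components are projective planes, homologous modulo $2$ to the $E_j^+$. So the sum vanishes in $H_2(X;\z)$. It is nonzero in $\bar A$, since its image in $\bar I$ is nonzero. Hence it equals $k$.

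\noindent{\bf Proof of (iii)}: By (i), $w_2(X)$ is pulled back from a class $v\in H^2(Q;\z)$. Give the mod $2$ chains of $[-1,1]$ the basis consisting of one endpoint, the edge, and the boundary of the edge. This yields the standard splitting $H_2(Q;\z)=\bigoplus_JH_1(\Delta_J;\z)$, taken over the full subcomplexes $\Delta_J$ of $\Delta$. Each summand is generated by chordless cycles, and these may be taken of length at least four because $\Delta$ is flag. Such a cycle corresponds to a sum of closed surfaces $\Sigma\subset Q$, each invariant under sign changes of the coordinates in the cycle.

Let $\tau$ change the signs of two non-adjacent coordinates in the cycle. Then $\tau$ acts freely on $Q$. The same construction over $Q/\tau$ gives a manifold that is doubly covered by $X$, so $v$ is pulled back from $Q/\tau$. Since $\Sigma\to\Sigma/\tau$ has degree two, $v(\Sigma)=0$.
\end{proof}

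\subsection{The manifolds $X_g$}
Choose a spanning tree $T_1$ of $Q$, a lift of it to $\widetilde Q$, and a leaf $j_0$ of that lift. For $g\in\pi$, form an embedded tree $T_g\subset Q$ by replacing the edge at this leaf with an arc whose lift ends at $gj_0$. This is possible by general position.

Let $I_g\subset I$ be the rank $n$ sublattice that belongs to the vertices of the lift of $T_g$, so that $I=\Lambda\otimes I_g$. Let $x_g\in A$ be the sum of the $E_j^+$ over these vertices. Then
\begin{equation}\label{eq:xg}
x_g=x_1+(g-1)E_{j_0}^+.
\end{equation}
Let $f_g$ be the $\Lambda$-linear isometry of $I$ that multiplies $e_{j_0}$ and $e'_{j_0}$ by $g$ and fixes the other basis vectors of $I_1$. It carries $I_1$ to $I_g$.

\begin{lem}\label{lem:lift}
The map $f_g$ lifts to an isometry $\tilde f_g$ of $(A,\lambda_X)$ that fixes $k$.
\end{lem}

\begin{proof}
The map $f_g-\id$ sends the free module $I$ into $A/\Rad$. Lift it to $s\colon I\to A$ as follows. Choose any lift $s(e_{j_0})$, put $s(e'_{j_0}):=(g-1)E_{j_0}^+-s(e_{j_0})$, and let $s$ vanish on the other basis vectors of $I_1$. Let $\tilde f_g$ be the sum of the identity and the composite $A\to I\xrightarrow{s}A$. It is the identity on $\Rad$ and induces $f_g$ on $A/\Rad$, so it is an isometry. It sends $x_1$ to $x_g$, and both represent $k$.
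\end{proof}

Bannai \cite{Ba} proved that in every rank at least $43$ there is an odd definite unimodular lattice whose only automorphisms are $\pm1$. Such a lattice is indecomposable. We fix a negative definite one, $U$, of rank $n$.

Let $\bH$ be the hyperbolic plane. The lattices $I_1\oplus\bH$ and $U\oplus\bH$ are odd, indefinite and unimodular with the same rank and signature, so they are isometric. Write $I_1\oplus\bH=U_1\oplus\bH_1$ accordingly. Applying $f_g\oplus\id$ gives a splitting $I_g\oplus\bH=U_g\oplus\bH_g$.

Let $N_g\subset X$ be the preimage of a regular neighborhood of $T_g$. It is simply connected. As in the proof of Lemma~\ref{lem:kummer}(i), $H_2(N_g)$ maps onto the even sublattice of $I_g$. So $\bH_g$ lifts to a hyperbolic plane in $H_2(N_g\#(S^2\times S^2))$, which we also denote by $\bH_g$. In a compact simply connected spin $4$-manifold, every hyperbolic plane is carried by a topological connected summand $S^2\times S^2$ \cite[Theorem~10.3]{FQ}. Splitting off this summand produces a closed spin manifold $X_g$ with a homeomorphism
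\begin{equation}\label{eq:stable}
X_g\#(S^2\times S^2)\cong X\#(S^2\times S^2).
\end{equation}
Here $\pi_2X_g$ is the orthogonal complement of $\Lambda\otimes\bH_g$ in $A\oplus(\Lambda\otimes\bH)$. The inclusion is split and preserves the $k$-invariant. Moreover, $\pi_2X_g/\Rad$ is the even sublattice of $\Lambda\otimes U_g$.

The isometry $\tilde f_g\oplus\id$ takes $\bH_1$ to $\bH_g$ modulo $\Rad$, so it identifies their orthogonal complements. By Lemma~\ref{lem:lift} and \eqref{eq:H3}, all the $X_g$ have isomorphic quadratic $2$-types. Together with \eqref{eq:stable}, this gives parts (i) and (ii) of Theorem~\ref{thm:three} for any two of the $X_g$.

\subsection{Distinguishing the homotopy types}
Call $x\in\pi_2X_g$ \emph{admissible} if it represents $k$ and its image in $\Lambda\otimes U_g$ lies in a single $\pi$-translate of $U_g$.

\begin{lem}\label{lem:admissible}
Admissible classes have the following properties.
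\begin{enumerate}
\item Every homotopy equivalence $X_g\to X_{g'}$ preserves admissibility.
\item The invariant $q$ takes the same value on all admissible classes of $X_g$.
\item Admissible classes exist, and this value is $\chi\mapsto q(x_1)(\chi)+\chi(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
\noindent{\bf Proof of (i)}: The reduced lattices are negative definite, so the equivalence preserves orientation and induces an isometry between them. It also preserves $k$, which generates the kernel of the map to $H_2(-;\z)$. It remains to recover the translates of $U_g$ from the lattice $L:=\pi_2X_g/\Rad$.

First, $\Lambda\otimes U_g$ is the set of $v\in L\otimes\Q$ that pair integrally with $L$. Indeed, let $v$ have this property, and let $y\in\Lambda\otimes U_g$ have odd square. Choose $y'$ of odd square in a translate of $U_g$ orthogonal to $v$. Then $y+y'\in L$, so $v$ pairs integrally with $y$. By unimodularity, $v\in\Lambda\otimes U_g$.

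Second, the translates of $U_g$ are the indecomposable summands of $\Lambda\otimes U_g$, and these are unique by Kneser's argument \cite{Kn}, which applies in infinite rank. Namely, form a graph on the nonzero vectors that are not sums of two nonzero orthogonal vectors, joining two of them if they are not orthogonal. The summands are spanned by the components of this graph.

\noindent{\bf Proof of (ii)}: An admissible class $x$ is divisible by two in $H_2(X_g;\Z)$, so $x\cdot x$ is divisible by four. By \eqref{eq:q2}, $q(x)$ is unchanged when $x$ is translated. It therefore suffices to compare admissible classes $x,x'$ whose images both lie in $1\otimes U_g$. Since both represent $k$, we can write
\[
x'-x=2y+\sum_i(g_i-1)y_i\qquad\text{with }y,y_i\in\pi_2X_g.
\]
The maps $\epsilon,\chi\colon\Lambda\to\Z$ induce maps $\pi_2X_g\to\Lambda\otimes U_g\to U_g$, which we denote by the same letters. Ordinary intersection numbers are computed in $U_g$ after applying $\epsilon$. We have $\chi(x)=\chi(x')=0$, and hence
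\[
\sum_i\chi(g_i)\epsilon(y_i)=-2\chi(y).
\]
By \eqref{eq:q1}, adding $2y$ to $x$ changes $q(x)(\chi)$ by $\epsilon(x)\cdot\chi(y)$. Adding the terms $(g_i-1)y_i$ one at a time does not alter the image under $\epsilon$. By \eqref{eq:q2}, these terms cause the further change
\[
\tfrac12\,\epsilon(x+2y)\cdot\sum_i\chi(g_i)\epsilon(y_i)=-\epsilon(x+2y)\cdot\chi(y).
\]
The two changes cancel modulo $2$.

\noindent{\bf Proof of (iii)}: The image of $x_g$ is a characteristic vector of $I_g\oplus\bH=U_g\oplus\bH_g$. So its component in $\bH_g$ has the form $2y$ with $y\in\bH_g$, and $x_g-2y$ is an admissible class of $X_g$. Since $\lambda(y,x_g)$ is an integer multiple of $1\in\pi$, formula \eqref{eq:q1} gives $q(x_g-2y)=q(x_g)$. Finally, $x_1\cdot E_{j_0}^+=-2$. So \eqref{eq:xg} and \eqref{eq:q2} give $q(x_g)(\chi)=q(x_1)(\chi)+\chi(g)$.
\end{proof}

Evaluation maps $\pi$ onto the nonzero group $\Hom(H^1(\pi;\Z),\z)$. By Lemma~\ref{lem:admissible}(iii), we can choose $g$ and $g'$ so that $q$ vanishes on the admissible classes of $M:=X_g$ but not on those of $M':=X_{g'}$. By Lemma~\ref{lem:admissible}(i) and the naturality of $q$, there is no homotopy equivalence from $M$ to $M'$, whatever automorphism of $\pi$ it might induce. This proves Theorem~\ref{thm:three}.\qed

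\end{document}
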